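# DNF Sparsification and a Switching Lemma with Nearly Logarithmic Seed Length

Claude

*Autonomous unpublished manuscript*

## Abstract

Håstad's switching lemma says that a DNF formula of width $w$ becomes a shallow decision tree under a random restriction that leaves an $\Omega(1/w)$ fraction of the variables free. We prove a fully derandomized version. For formulas with $\mathrm{poly}(n)$ terms and width $w=O(\log n)$, we sample both the free variables and the values of the others from $\tilde O(\log n)$ random bits. The restriction leaves a $w^{-1-o(1)}$ fraction of the variables free, and with probability $1-1/\mathrm{poly}(n)$ the formula becomes exactly a decision tree of depth $O(\log n)$. The seed length is optimal up to a factor $\mathrm{poly}(\log\log n)$. Earlier constructions either used $\Omega(\log^2 n)$ bits or left only an $n^{-\Omega(1)}$ fraction of the variables free.

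As an application, we give a deterministic algorithm, running in time $n^{\mathrm{poly}(\log\log n)}$, that finds the majority value of a polynomial-size depth-$d$ circuit with at most $2^{n/(\log n)^{d-2+o(1)}}$ exceptional inputs. The best previous running time in this range, due to Tell, was $2^{\tilde O(\log^3 n)}$.

## 1 Introduction

The standard way to simplify a DNF formula is to fix most of its variables at random. A *restriction* $\rho\in\{0,1,*\}^n$ assigns values to some variables and leaves the others, its *stars*, free. We write $f_\rho$ for the restricted function, and $\mathrm{DT}(f)$ for the least depth of a decision tree computing $f$.

Suppose $f$ has width $w$, and $\rho$ stars each variable independently with probability $1/(10w)$ and gives the rest uniform values. Håstad's switching lemma [Hås86] states that $\Pr[\mathrm{DT}(f_\rho)\ge t]\le 2^{-t}$. In applications to circuits, both $w$ and $t$ are logarithmic in the circuit size, so that one can take a union bound over the gates.

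Such a restriction costs $\Omega(n)$ random bits. In this work we show that a nearly logarithmic number is enough.

**Definition 1.1.** A distribution on restrictions is *$p$-regular* if the events $\rho_i=*$ are pairwise independent and have probability $p$. It is *explicit with seed length $r$* if it can be sampled from $r$ uniform bits in time $\mathrm{poly}(n,r)$.

**Theorem 1.2.** *Let $m\ge n$ and $w,D\ge1$, and put $N=w+D+\log m$. There is an explicit $p$-regular distribution on restrictions, with $p=\Omega(w^{-1-o(1)})$ and seed length $O(N\log^6N)$, such that for every DNF $f$ of width at most $w$ with at most $m$ terms,*
$$\Pr[\mathrm{DT}(f_\rho)\ge t]\le 2^{1-t}\qquad\text{for all } t\le D .$$

For $m=\mathrm{poly}(n)$ and $w,D=O(\log n)$, the seed length is $O(\log n\,(\log\log n)^6)$. At least $D-1$ bits are necessary: a restriction with $D$ stars fails on the OR of those variables, so its probability is at most $2^{1-D}$. Our star probability falls short of Håstad's by a factor $w^{o(1)}$. Theorem 4.1 gives a trade-off between this factor and the seed length.

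The theorem extends to circuits of any constant depth. The size of a circuit is its number of AND and OR gates, and its inputs are literals.

**Corollary 1.3.** *Fix $d\ge1$. Let $m\ge n$ and $0<\varepsilon<1$, and put $t=\lceil\log(2m/\varepsilon)\rceil$. There is an explicit $p$-regular distribution, with $p=\Omega(t^{-(d-1)-o(1)})$ and seed length $O(t\log^6t)$, with the following property. For every circuit of depth $d$ and size $m$, with probability at least $1-\varepsilon$, every gate becomes a decision tree of depth less than $t$.*

### 1.1 Pseudorandom Restrictions and Quantified Derandomization

Derandomized switching lemmas go back to Ajtai and Wigderson [AW85], who chose the stars pseudorandomly and left the values truly random. Gopalan, Meka and Reingold [GMR13] derived such a lemma from DNF sparsification. They halve the width in each of $\log w$ rounds, and obtain an $\varepsilon$-approximation of the restricted formula for $p=(w\log(1/\varepsilon))^{-O(\log w)}$. Kelley [Kel21] matched Håstad's parameters with pseudorandom stars. These results all spend one random bit on each fixed variable.

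A *full* derandomization also chooses the values from a short seed. Agrawal [Agr01] and Goldreich and Wigderson [GW14] did this with $O(\log n)$ bits, but with $p$ polynomially small in $n$.

Trevisan and Xue [TX13], Servedio and Tan [ST19] and Lyu [Lyu22] reached $p=\Omega(1/w)$ by using pseudorandom generators for CNFs. In Lyu's lemma, values that $\delta$-fool CNFs give failure probability $(10pw)^t+(4m)^{t+w}\delta$. For $w,t=\Theta(\log m)$ this requires $\delta=2^{-\Omega(\log^2m)}$. The seed length is then $\Omega(\log^2m)$ for any generator, and $\tilde O(\log^3m)$ for that of [DETT10]. Tell's switching lemma [Tel19] also uses $\tilde O(\log^3 m)$ bits in this range.

It seems hard to do much better by fooling CNFs. A generator with error $1/\mathrm{poly}(m)$ and seed length $\tilde O(\log m)$ would give depth-three lower bounds of $2^{n^{1-o(1)}}$. Even after recent progress, the known bounds are $2^{n^{1/2+o(1)}}$ [OAI26, LiZ26].

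One motivation for short seeds is *quantified derandomization* [GW14]. Here we are given a circuit that takes the same value on all but $B$ of its inputs, and must find that value deterministically. For polynomial-size circuits of depth $d$, Goldreich and Wigderson gave a polynomial-time algorithm for $B=2^{n^{0.99}}$. Tell [Tel19] handled $B=2^{\Omega(n/\log^{d-2}n)}$ in time $2^{\tilde O(\log^3n)}$. He also showed that lowering the exponent $d-2$ by a large enough constant makes the problem as hard as ordinary derandomization of circuits of smaller depth.

#### Our Results

Theorem 1.2 gives essentially Tell's value of $B$ in almost polynomial time.

**Theorem 1.4.** *Fix $d\ge2$ and $c\ge1$. For some $B=2^{\Omega(n/(\log n)^{d-2+o(1)})}$, quantified derandomization of circuits of depth $d$ and size $n^c$ with at most $B$ exceptional inputs can be solved in deterministic time $n^{O((\log\log n)^6)}$.*

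Our proof of Theorem 1.2 does not fool CNFs. It needs only *upper* bounds on the probabilities of rare events, and it can afford to compare with a random restriction that has slightly more stars. Small-bias distributions give such bounds with optimal dependence on the error, up to logarithmic factors (Lemma 2.3).

A second obstacle is that a path of length $t$ in the canonical decision tree may involve $t$ terms and $tw$ variables. We therefore reduce the width in rounds, as in [GMR13]. In each round we account only for those terms on the path that failed to shrink. Each of them is so unlikely that a few suffice to certify failure. Sparsification (Lemma 2.4) keeps the number of these certificates small.

Several ingredients come from earlier work. The polynomial in Lemma 2.3 follows Bazzi and Razborov [Baz09, Raz09], and we bound its $\ell_1$ norm as in [DETT10]. The new step there is an average over random sets of discarded variables. Lemma 2.4 is a derandomized relative of the sparsification theorems in [GMR13, LZ19, LWZ20], and its notion of a useless term is from [LWZ20]. The counting in Section 3 adapts Razborov's encoding argument [Raz95]. Related one-sided bounds for spread DNFs under limited independence were recently proved by the moment method in [CFMSY26].

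## 2 DNF Sparsification under Small-Bias Restrictions

A DNF is an ordered list of terms. A term is a set of literals on distinct variables, identified by its position in the list, and $\mathrm{var}(T)$ is its set of variables. A restriction *satisfies* a term if it makes every literal true; a star makes no literal true. We obtain $f_\rho$ by deleting falsified terms and true literals, keeping the order. For a partial assignment $\tau$, we write $\rho[\tau]$ for $\rho$ overwritten by $\tau$. Logarithms are base two.

For a real function $h$ on a Boolean cube, let $L_1(h)=\sum_S|\hat h(S)|$. This norm is submultiplicative. We write $h^{\le k}$ for the part of $h$ of degree at most $k$. A distribution is *$\gamma$-biased* if every nonconstant character has expectation at most $\gamma$ in absolute value. It then changes the expectation of $h$ by at most $\gamma L_1(h)$. Such distributions on $\ell$ bits can be sampled explicitly from $O(\log(\ell/\gamma))$ bits [NN93].

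**Fact 2.1** ([Man95]). *There is a constant $C_0$ such that $L_1(h^{\le k})\le(C_0u)^k$ for all $k,u\ge1$ and every CNF $h$ of width at most $u$.*

**Definition 2.2.** Let $q=2^{-a}\le2^{-10}$ and $b=a+1$. A string $z\in(\{0,1\}^b)^n$ defines a restriction as follows. Variable $i$ is a star if the first $a$ bits of block $i$ are all $1$, and otherwise takes the value of the last bit. If $z$ is $\gamma$-biased, we call the result a *$(q,\gamma)$-restriction*.

Throughout, $\sigma$ denotes the restriction defined by a uniform $z$. We let $y$ be obtained from $\sigma$ by turning each coordinate into a star independently with probability $q$. Thus the coordinates of $y$ are independent, and each takes either Boolean value with probability $\theta/2$, where $\theta=(1-q)^2$.

### 2.1 Comparison with Truly Random Restrictions

**Lemma 2.3.** *There is a constant $C_1$ for which the following holds. Let $P\subseteq[n]$ and $\pi\in\{0,1,*\}^P$. Let $g$ be a DNF on the variables outside $P$, of width at most $u$ and with at most $M$ terms, where $u,M\ge1$. Let $0<\delta<1$, and let $\rho$ be a $(q,\gamma)$-restriction with*
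$$\log\frac1\gamma\ \ge\ C_1\Big(|P|+u+\frac bq\,\log\frac{2M}{\delta}\,\log(2bu)\Big).\tag{2.1}$$
*Then*
$$\Pr[\rho|_P=\pi\text{ and }\rho\text{ satisfies no term of }g]\ \le\ 2\Pr[\sigma|_P=\pi]\cdot\Pr[y\text{ satisfies no term of }g]+\delta .$$

*Proof.* Let $E_i(z)$ indicate that the restriction defined by $z$ satisfies the $i$th term of $g$. Let $H$ contain each variable outside $P$ independently with probability $q$, and let $I(H)$ index the terms having no variable in $H$. Define
$$v_{i,H}=\mathbf 1[i\in I(H)]\prod_{j<i,\ j\in I(H)}(1-E_j),\qquad v_i=\mathbb E_H\,v_{i,H},\qquad \varphi=\mathbb E_H\prod_{j\in I(H)}(1-E_j).$$
Telescoping gives $\varphi=1-\sum_iE_iv_i$. Also $0\le\varphi\le1$, and the uniform expectation of $\varphi$ is $\Pr[y\text{ satisfies no term of }g]$.

Put $k=\lceil q^{-1}\ln(4M^2/\delta)\rceil$. A set $S$ of more than $bk$ bits meets more than $k$ blocks. The function $v_{i,H}$ does not depend on the blocks in $H$ or $P$, so $\hat v_{i,H}(S)=0$ unless $S$ avoids all of them. By Cauchy–Schwarz,
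$$\hat v_i(S)^2\le(1-q)^k\,\mathbb E_H\big[\hat v_{i,H}(S)^2\big].$$
Summing over $S$ gives $\|v_i-v_i^{\le bk}\|_2^2\le(1-q)^k$.

Now let $\Gamma=1-\sum_iE_i\,v_i^{\le bk}$. Then $\|\Gamma-\varphi\|_2\le M(1-q)^{k/2}$, so under the uniform distribution
$$\mathbb E[\Gamma^2]\le2\,\mathbb E[\varphi]+2M^2(1-q)^k\le2\,\mathbb E[\varphi]+\delta/2 .$$

Let $J(z)$ indicate that the restriction equals $\pi$ on $P$. If no term is satisfied then $\Gamma=1$, so $J\Gamma^2$ is at least the indicator of the event in the lemma. Since $J$ and $\Gamma$ depend on disjoint blocks, the probability of that event is at most
$$\mathbb E[J]\,\mathbb E[\Gamma^2]+\gamma\,L_1(J\Gamma^2),$$
where the expectations are uniform.

The indicator that one variable receives a given symbol of $\{0,1,*\}$ has $L_1$ norm at most $2$. Each $v_{i,H}$ is a CNF of width at most $bu$. Fact 2.1 therefore gives
$$L_1(J\Gamma^2)\le2^{|P|}\big(1+M2^u(C_0bu)^{bk}\big)^2 .$$
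By (2.1) with $C_1$ large, $\gamma$ times this quantity is at most $\delta/2$. ∎

### 2.2 Exact Sparsification

An approximation to a formula under the uniform distribution need not survive a pseudorandom restriction. We need a sparsification that becomes exact once the restriction is applied.

**Lemma 2.4.** *Let $h$ be a DNF of width at most $u$ with at most $m$ terms, and let $K\ge1$ be an integer. There is a set $\mathrm{Top}(h)$ of at most $2(6K)^u$ terms with the following property. Let $\rho$ be a $(q,\gamma)$-restriction, where (2.1) holds with $P=\emptyset$, $M=m$ and $\delta=2^{-K}$. Then with probability at least $1-3m2^{-K}$, for every $x\in h^{-1}(1)$ extending $\rho$, the first term satisfied by $x$ lies in $\mathrm{Top}(h)$.*

*Proof.* For a term $T$, let $h^T$ be the list of terms preceding $T$, restricted by the assignment to $\mathrm{var}(T)$ that satisfies $T$. Put $T$ in $\mathrm{Top}(h)$ if
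$$\Pr[y\text{ satisfies no term of }h^T]>2^{-K}.$$

For any other $T$, Lemma 2.3 shows that $\rho$ satisfies a term of $h^T$ except with probability $3\cdot2^{-K}$. When it does, every extension of $\rho$ that satisfies $T$ also satisfies an earlier term. A union bound proves the stated property.

To bound $|\mathrm{Top}(h)|$, we pass to a unate subfamily as in [GMR13]. Choosing one literal of each variable at random, we find a set $\mathcal L$ of literals on distinct variables such that the family $\mathcal H$ of top terms contained in $\mathcal L$ has size at least $2^{-u}|\mathrm{Top}(h)|$.

Let $Y$ contain each literal of $\mathcal L$ independently with probability $1/(3K)$. For $T\in\mathcal H$, let $\lambda_T$ be the probability that $Y\cup T$ contains no member of $\mathcal H$ preceding $T$. The union of $K$ independent copies of $Y$ contains each literal independently with probability at most $1/3$. On the other hand, $y$ satisfies each literal independently with probability $\theta/2\ge1/3$. Hence
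$$\lambda_T^K\ge\Pr[y\text{ satisfies no term of }h^T]>2^{-K},$$
and $\lambda_T>1/2$.

It follows that $T$ is the first member of $\mathcal H$ contained in $Y$ with probability at least $(3K)^{-u}/2$. These events are disjoint, so $|\mathcal H|\le2(3K)^u$. ∎

## 3 Reducing the Width

Fix $m,w,D\ge1$ and a power of two $R$ with $2\le R\le2w$. Let $L$ be the least integer with $R^L>w$, and set
$$N=w+D+\log m,\qquad q=\frac1{512R},\qquad\xi=\frac1{4L},\qquad\log\frac1\gamma=C_2R^2N\log^3N,\tag{3.1}$$
where $C_2$ is a large constant. Each round will reduce the width by a factor $R$.

We cannot expect every term to shrink, because the failure probability we want may be far smaller than $2^{-w}$. We will instead show that the terms on any one path of the decision tree shrink, apart from a small set of marked variables.

### 3.1 Witnesses

**Definition 3.1.** A *witness* for a DNF $f$ consists of a point $x\in\{0,1\}^n$, terms $T_1,\dots,T_r$ of $f$, and sets $V_i\subseteq\mathrm{var}(T_i)$, such that for every $i$:

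- (a) $x$ satisfies the literals of $T_i$ outside $V_i$, and $T_i$ has no variable in $V_{i+1}\cup\dots\cup V_r$;
- (b) every term preceding $T_i$ in $f$ has a literal that is false under $x$ on a variable outside $V_i\cup\dots\cup V_r$.

By (a) the sets $V_i$ are disjoint. The *size* of the witness is $\sum_i|V_i|$.

**Lemma 3.2.** *If $\mathrm{DT}(f)\ge t$, then $f$ has a witness of size at least $t$.*

*Proof.* The canonical decision tree repeatedly takes the first term not falsified by the answers so far and queries all its unqueried variables. It stops when that term is satisfied or no term is left. Take an input $x$ on which it makes at least $t$ queries. Let $T_i$ be the term used in step $i$, and let $V_i$ be the set queried in that step. Conditions (a) and (b) follow directly. ∎

A witness for $f_\rho$ has a *lift* to $f$: overwrite $x$ with the values fixed by $\rho$, and replace each term by the term of $f$ it came from. The lift is a witness, since each term deleted by $\rho$ is false on a fixed variable. Its point extends $\rho$, and its sets $V_i$ consist of stars of $\rho$.

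**Definition 3.3.** A *mark* is either a set $Q$ of fewer than $D$ variables, with weight $\mathrm{wt}(Q)=2^{|Q|}$, or the symbol $\top$, with weight $2^D$. A set $Q$ *$u$-covers* a witness if each term of the witness has fewer than $u$ variables outside $Q$. The symbol $\top$ $u$-covers every witness, for every $u$.

### 3.2 One Round

The following lemma is the main step of the proof.

**Lemma 3.4.** *Let $u\in\{R,R^2,\dots,R^L\}$ and $u'=u/R$. Let $f$ be a DNF with at most $m$ terms, and let $Q$ be a mark. One can associate with every restriction $\rho$ a list $\mathcal C(\rho)$ of marks such that:*

1. *every witness for $f_\rho$ whose lift is $u$-covered by $Q$ is $u'$-covered by a member of $\mathcal C(\rho)$;*
2. *if $\rho$ is a $(q,\gamma)$-restriction, then*
$$\mathbb E\sum_{Q'\in\mathcal C(\rho)}\mathrm{wt}(Q')\ \le\ \big(1+3\cdot20^{-u'}+\xi\big)\,\mathrm{wt}(Q).$$

The proof uses the parameters
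$$K=\lceil\log(6m2^D/\xi)\rceil,\qquad s_0=\lceil D/u'\rceil,\qquad Z=6^Ds_0\big(2(30K)^u\big)^{s_0},\qquad\delta=\frac{\xi}{2^{D+1}Z}.$$
It also uses two estimates, which we verify in Appendix A.

**Fact 3.5.**

*(i) We have $\kappa:=(1-q)^{-u}\sum_{i\ge u'}\binom ui(8q/\theta)^i\le20^{-u'}$.*

*(ii) If $C_2$ is large enough, then (2.1) holds whenever $|P|\le D+s_0u$, $M\le s_0m$, and the error is $\delta$ or $2^{-K}$.*

*Proof of Lemma 3.4.* If $Q=\top$, take $\mathcal C(\rho)=(\top)$. Otherwise, let $g$ be the sublist of $f$ formed by the terms with fewer than $u$ variables outside $Q$.

**Sparsification.** For $\tau\in\{0,1\}^Q$, the formula $g_\tau$ has width less than $u$. Let $\mathrm{Top}(\tau)$ be the set of terms of $g$ corresponding to $\mathrm{Top}(g_\tau)$. Call $\rho$ *bad* if the conclusion of Lemma 2.4 fails for some $g_\tau$. Then
$$\Pr[\rho\text{ is bad}]\le2^{|Q|}\cdot3m2^{-K}\le2^{|Q|}\,2^{-D}\,\xi/2.\tag{3.2}$$

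**Records.** A *record* $\Lambda$ of length $s$, where $1\le s\le s_0$, consists of:

- terms $T^1,\dots,T^s$ of $g$;
- sets $F_j\subseteq\mathrm{var}(T^j)$ with $|F_j|\ge u'$, where $F_j$ is disjoint from $Q$ and from the variables of $T^1,\dots,T^{j-1}$;
- a subset $Q_0\subseteq Q$;
- assignments $\alpha,\beta\in\{0,1\}^{Q\cup F}$ that agree on $Q\setminus Q_0$, where $F=\bigcup_jF_j$.

Let $\tau^j\in\{0,1\}^{Q\cup F}$ equal $\beta$ on the variables that appear in $T^1,\dots,T^{j-1}$, and equal $\alpha$ on the others. We require that $T^j\in\mathrm{Top}(\tau^j|_Q)$ for every $j$. We call $(Q_0,\alpha|_Q,\beta|_Q)$ the *header* of the record.

There are at most $6^{|Q|}$ headers. Given the header and the earlier terms, $\tau^j|_Q$ is determined. There are then at most $2(6K)^u$ choices for $T^j$, and at most $5^u$ choices for $(F_j,\alpha|_{F_j},\beta|_{F_j})$. So there are at most $Z$ records.

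We say that $\Lambda$ *occurs* for $\rho$ if:

- $\rho$ has stars on $Q_0\cup F$ and agrees with $\alpha$ on $Q\setminus Q_0$; and
- for every $j$, the term $T^j$ is the first term of $g$ satisfied by $\rho[\tau^j]$.

The list $\mathcal C(\rho)$ contains the following marks. First, it contains the set of stars of $\rho$ in $Q$. Second, it contains $\top$ if $\rho$ is bad. Third, for every record that occurs, it contains $Q_0\cup F$ if this set has fewer than $D$ elements, and $\top$ otherwise.

**Proof of (1).** We may assume that $\rho$ is not bad. Consider the lift $(x,T_i,V_i)$ of a witness for $f_\rho$, and suppose $Q$ $u$-covers it. All its terms belong to $g$. Let $Q_0$ be the set of stars in $Q$.

Scan $T_1,\dots,T_r$ in order. *Pick* a term if it has at least $u'$ starred variables outside $Q$ and outside the terms already picked. Stop once $s_0$ terms have been picked. If no term is picked, then $Q_0$ $u'$-covers the witness for $f_\rho$.

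Otherwise, let $T^1,\dots,T^s$ be the picked terms and $V^1,\dots,V^s$ their sets in the witness. Let $F_j$ be the set of new starred variables of $T^j$. Every starred variable of a picked term lies in $Q_0\cup F$.

Let $x^j$ be obtained from $x$ by resetting $V^i$ so as to satisfy $T^i$, for every $i\ge j$. Only stars are changed, so $x^j$ extends $\rho$. By (a), $x^j$ satisfies $T^j$. By (b), it satisfies no earlier term. Since $\rho$ is not bad, $T^j\in\mathrm{Top}(x^j|_Q)$.

Let $\alpha$ and $\beta$ be the restrictions of $x^1$ and $x$ to $Q\cup F$. We claim that $\tau^j=x^j|_{Q\cup F}$. A variable of $T^1,\dots,T^{j-1}$ lies outside $V^j\cup\dots\cup V^s$ by (a), so $x^j$ agrees with $x$ on it. Any other variable lies outside $V^1\cup\dots\cup V^{j-1}$, so $x^j$ agrees with $x^1$ on it. This proves the claim.

Thus $x^j$ extends $\rho[\tau^j]$, and $\rho[\tau^j]$ assigns every variable of $T^j$. We have found a record that occurs. If $s=s_0$, then $|F|\ge D$ and the record contributes $\top$. If $s<s_0$, the scan reached the end, so every term of the witness has fewer than $u'$ starred variables outside $Q_0\cup F$. In both cases the contributed mark $u'$-covers the witness for $f_\rho$.

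**Proof of (2).** The first member of $\mathcal C(\rho)$ has weight at most $2^{|Q|}$. By (3.2), bad restrictions contribute at most $2^{|Q|}\xi/2$ in expectation. It remains to bound the contribution of the records. We ignore those that occur for no restriction.

Fix a record $\Lambda$. Let $G$ be the set of variables of its terms outside $Q\cup F$, so that $|G|\le su$, and put $P=Q\cup F\cup G$. If $\Lambda$ occurs, then $\rho$ satisfies the literals of these terms on $G$. Hence $\rho|_P$ equals a string $\pi$ that depends only on $\Lambda$.

Define a DNF $g^\Lambda$ as follows. For each $j$, and each term $T$ of $g$ preceding $T^j$ whose literals on $P$ are satisfied by $\pi[\tau^j]$, include the part of $T$ outside $P$. This formula has width at most $u$ and at most $s_0m$ terms. The record occurs exactly when $\rho|_P=\pi$ and $\rho$ satisfies no term of $g^\Lambda$.

The mark contributed by $\Lambda$ has weight $\min(2^{|Q_0|+|F|},2^D)$. By Lemma 2.3, its expected contribution is at most $2\mu_\Lambda+2^D\delta$, where
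$$\mu_\Lambda=2^{|Q_0|+|F|}\,\Pr[\sigma|_P=\pi]\cdot\Pr[y\text{ satisfies no term of }g^\Lambda].$$
The error terms sum to at most $2^DZ\delta=\xi/2$.

To sum the $\mu_\Lambda$, regard $y$ as a restriction of the variables outside $Q$. Let $A_\Lambda$ be the event that $y$ equals $\alpha$ on $F$, equals $\pi$ on $G$, and satisfies no term of $g^\Lambda$. Comparing probabilities one coordinate at a time gives
$$\mu_\Lambda=2^{|Q_0|}\Pr[\sigma|_Q=\pi|_Q]\cdot\Big(\frac{4q}\theta\Big)^{|F|}(1-q)^{-|G|}\,\Pr[A_\Lambda].\tag{3.3}$$

Fix $y$, the length $s$ and the header, and consider the records for which $A_\Lambda$ holds. For such a record, $y[\tau^j]$ agrees with $\pi[\tau^j]$ on $P$. So $T^j$ is the first term of $g$ satisfied by $y[\tau^j]$.

On $F_j\cup\dots\cup F_s$ we have $\tau^j=\alpha=y$. Hence $y[\tau^j]$, and with it $T^j$, is determined by $y$, the header, and the triples $(T^i,F_i,\beta|_{F_i})$ for $i<j$. The record is therefore specified by choosing, for $j=1,\dots,s$ in turn, the set $F_j$ and the values of $\beta$ on it. There are at most $\binom ui2^i$ choices with $|F_j|=i$. It follows that
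$$\sum_{\Lambda}\Big(\frac{4q}\theta\Big)^{|F|}(1-q)^{-|G|}\,\mathbf 1[A_\Lambda]\ \le\ \kappa^s,$$
where the sum is over the records of length $s$ with the given header.

Finally, the sum of $2^{|Q_0|}\Pr[\sigma|_Q=\pi|_Q]$ over all headers factors over the variables of $Q$. A variable outside $Q_0$ contributes $1-q$, and a variable in $Q_0$ contributes $4\cdot2q$. The sum is thus $(1+7q)^{|Q|}\le2^{|Q|}$. By (3.3) and Fact 3.5,
$$2\sum_\Lambda\mu_\Lambda\ \le\ 2^{|Q|}\cdot\frac{2\kappa}{1-\kappa}\ \le\ 2^{|Q|}\cdot3\cdot20^{-u'} .$$
Adding the contributions proves (2). ∎

## 4 A Derandomized Switching Lemma

We now state Theorem 1.2 with its full range of parameters.

**Theorem 4.1.** *Let $n,m,w,D\ge1$, and let $R$ be a power of two with $2\le R\le2w$. Define $L$ and $N$ as in Section 3. There is an explicit $p$-regular distribution on restrictions with*
$$p=(512R)^{-L}\ \ge\ \frac{w^{-1-9/\log R}}{512R}$$
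*and seed length $O\big((R^2N\log^3N+\log n)\log N\big)$, such that for every DNF $f$ of width at most $w$ with at most $m$ terms, and every $t\le D$,*
$$\Pr[\mathrm{DT}(f_\rho)\ge t]\le2^{1-t}.$$

*Proof.* Take independent $(q,\gamma)$-restrictions $\rho^1,\dots,\rho^L$ with the parameters (3.1). Sample each underlying string as the XOR of a $\gamma$-biased string and an independent string whose blocks are uniform and pairwise independent. This does not increase the bias, and it makes each $\rho^\ell$ $q$-regular.

Let $\rho$ give each variable the first Boolean value it receives from $\rho^1,\dots,\rho^L$, and a star if there is none. Then $\rho$ is $q^L$-regular. Each round uses $O(\log(1/\gamma)+\log n)$ bits, and $L\le1+\log w/\log R$. This gives the bounds on $p$ and the seed length.

Put $f^0=f$ and $f^\ell=(f^{\ell-1})_{\rho^\ell}$, so that $f^L=f_\rho$. We define lists of marks $\mathcal Q_\ell$, depending only on the first $\ell$ rounds, such that every witness for $f^\ell$ is $R^{L-\ell}$-covered by a member of $\mathcal Q_\ell$.

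Since $R^L>w$, we can take $\mathcal Q_0=(\emptyset)$. To obtain $\mathcal Q_\ell$, apply Lemma 3.4 to $f^{\ell-1}$ and each member of $\mathcal Q_{\ell-1}$, with $u=R^{L-\ell+1}$, and concatenate the resulting lists. Part (1) of the lemma preserves the covering property.

Let $\Phi_\ell$ be the total weight of $\mathcal Q_\ell$. Since $\rho^\ell$ is independent of the earlier rounds, part (2) gives
$$\mathbb E[\Phi_L]\ \le\ \prod_{i=0}^{L-1}\big(1+3\cdot20^{-R^i}+\xi\big)\ \le\ e^{3/19+1/4}\ <\ 2 .$$

Suppose $\mathrm{DT}(f^L)\ge t$, where $t\le D$. By Lemma 3.2, $f^L$ has a witness of size at least $t$, and some mark in $\mathcal Q_L$ $1$-covers it. That mark is either $\top$ or a set containing every variable of the witness's terms. In both cases its weight is at least $2^t$. Markov's inequality completes the proof. ∎

*Proof of Theorem 1.2.* Let $R$ be the least power of two that is at least $\max(2,\log w)$. Then $p=\Omega(w^{-1-O(1/\log\log w)})$ for large $w$. Since $\log n\le N$, the seed length is $O(N\log^6N)$. ∎

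Other choices of $R$ are useful too. A large constant $R$ gives $p=\Omega(w^{-1-\eta})$ for any fixed $\eta>0$, with seed length $O(N\log^4N)$ when $m\ge n$. Taking $\log R\approx\sqrt{\log w}$ brings $p$ within a factor $2^{O(\sqrt{\log w})}$ of Håstad's value, and costs a factor of the same form in the seed length.

## 5 Constant-Depth Circuits

Because our conclusion is exact and its failure probability is inverse polynomial, the usual depth reduction goes through unchanged.

*Proof of Corollary 1.3.* Apply $d$ independent restrictions from Theorem 1.2, each with $D=t$ and size bound $3m2^t$. Use $w=1$ for the first and $w=t$ for the others. The theorem applies to CNFs as well, by negation.

A gate of height one is a DNF or CNF of width one. Suppose that after $j$ restrictions, every gate of height at most $j$ is a decision tree of depth less than $t$. A gate of height $j+1$ has at most $3m$ inputs, so it is then a DNF or CNF of width at most $t$ and size at most $3m2^t$.

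Each gate therefore fails to simplify in its round with probability at most $2^{1-t}\le\varepsilon/m$. A union bound over the gates completes the proof. ∎

For quantified derandomization, let $C$ have depth $d$ and size $m=n^c$. By negating if necessary, assume its top gate is an OR. Let $\mathcal D$ be the distribution of Corollary 1.3 for depth $d-1$ and $\varepsilon=1/8$, with parameters $p$ and $t=O(\log n)$. Let $\mathcal Z$ be the support of an explicit $2^{-t-1}$-biased distribution on $\{0,1\}^n$, so that $|\mathcal Z|=\mathrm{poly}(n)$.

> **Algorithm MajorityValue**
>
> For each seed of $\mathcal D$, compute the restriction $\rho$.
> The seed votes $1$ if $C_\rho(z)=1$ for some $z\in\mathcal Z$, and votes $0$ otherwise.
> Return the majority vote.

*Proof of Theorem 1.4.* The running time is $2^{O(t\log^6t)}\mathrm{poly}(n)=n^{O((\log\log n)^6)}$. Let $B=2^{pn/4}$, which has the stated form. For large $n$ we have $B<2^{pn/2-t}$.

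Call $\rho$ *good* if it has at least $pn/2$ stars and $C_\rho$ has a DNF of width at most $t$. Apply Corollary 1.3 to the gates below the top gate, and Chebyshev's inequality to the number of stars. This shows that $\rho$ is good with probability at least $3/4$. We check that every good restriction votes correctly.

If $C$ accepts at most $B$ inputs, then $C_\rho\equiv0$, since a single term would give at least $2^{pn/2-t}$ accepted inputs. The vote is $0$.

If $C$ rejects at most $B$ inputs, then $C_\rho\not\equiv0$, so its DNF has a term. A term has $L_1$ norm one, so the small-bias distribution satisfies it with probability at least $2^{-t}-2^{-t-1}>0$. The vote is $1$. ∎

The inputs on which the algorithm evaluates $C$ do not depend on $C$. They form an explicit hitting set of size $n^{O((\log\log n)^6)}$ for all circuits of this size and depth that reject at most $B$ inputs.

## 6 Open Problems

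**Håstad's star probability.** We lose a constant factor in $p$ in every round. Can one have $p=\Omega(1/w)$ with seed length $\tilde O(w+D+\log(mn))$? One could also ask for a version of the multi-switching lemma [Hås14] with this seed length.

**Logarithmic seed length.** Seed length $O(\log n)$ with $p=1/\mathrm{poly}(\log n)$ would give polynomial-time quantified derandomization for $B=2^{n/\mathrm{poly}(\log n)}$. One of our logarithmic losses comes from Fact 2.1. It is the same loss that separates Mansour's theorem from his conjecture, which remains open.

**Deterministic DNF counting.** Lemma 2.3 is one-sided, and our restrictions are not claimed to preserve acceptance probability. Our results therefore do not give a fully polynomial deterministic approximation scheme for counting the solutions of a DNF. That problem, raised again in [GMR13], remains open.

## A Proofs from Section 3

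*Proof of Fact 3.5.* (i) We have $qu=u'/512$ and $\theta\ge0.998$. For $i\ge u'$,
$$\binom ui\Big(\frac{8q}\theta\Big)^i\le\Big(\frac{8e\,qu}{\theta\,i}\Big)^i\le\Big(\frac e{64\,\theta}\Big)^i\le23^{-i}.$$
The sum over $i\ge u'$ is at most $\frac{23}{22}\,23^{-u'}\le22^{-u'}$. Also $(1-q)^{-u}\le e^{2qu}=e^{u'/256}$. The product is at most $20^{-u'}$.

(ii) Since $u\le R^L\le wR$, we have $s_0u\le DR+u\le RN$. Also $s_0\le D$ and $K=O(N)$. Therefore
$$\log Z=O(RN\log N),\qquad\log(1/\delta)=O(RN\log N).$$
For either value of the error, the factor $\log(2M/\delta)$ in (2.1) is thus $O(RN\log N)$.

Since $R\le2w$, both $b$ and $\log(2bu)$ are $O(\log N)$. Finally, $1/q=512R$ and $|P|+u=O(RN)$. The right side of (2.1) is $O(R^2N\log^3N)$, which is at most $\log(1/\gamma)$ when $C_2$ is large enough. ∎
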